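\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Nonlocal Delaunay hypersurfaces]{Nonlocal Delaunay hypersurfaces from the cylinder to the spheres, and applications}
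\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension and for every fractional order, we construct a connected family of periodic hypersurfaces with constant nonlocal mean curvature which joins a straight cylinder to a row of vanishing, asymptotically round spheres. This answers the global continuation question of Cabr\'e, Fall, Sol\`a-Morales and Weth. In contrast with the classical Delaunay family, the topology changes at a hypersurface with conical singularities. As applications of the method, we prove that nonlocal catenoids exist for all orders, that every nonlocal Lawson cone is the asymptotic cone of smooth nonlocal minimal hypersurfaces, and that straight cylinders are the only solutions of the periodic fractional isoperimetric problem for large volume.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with periodic hypersurfaces of revolution with constant nonlocal mean curvature. It is useful to have the classical picture in mind. Write the points of $\R^{N+1}$ as $X=(x,z)\in\R\times\R^N$, and consider
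\begin{equation}\label{eq:E}
E=\{(x,z)\,:\,|z|<u(x)\}.
\end{equation}
The mean curvature of $\de E$ is constant if and only if $u$ solves a second order ordinary differential equation, which has a first integral. For $N\ge2$, one finds in this way the unduloids of Delaunay \cite{De,HY}. They form a one-parameter family which starts at a cylinder and, as the neck closes, ends at a chain of tangent spheres. Magnifying a small neck, one sees a catenoid. Our purpose is to establish the nonlocal counterpart of this picture, where no ordinary differential equation is available.

Let $N\ge1$, $n:=N+1$ and $\al\in(0,1)$. The nonlocal mean curvature of $E\subset\R^n$ at $X\in\de E$ is
\begin{equation}\label{eq:H}
H(E;X):=PV\int_{\R^n}\frac{1_{E^c}(Y)-1_E(Y)}{|X-Y|^{n+\al}}\,dY,
\end{equation}
see Caffarelli and Souganidis \cite{CS} and Caffarelli, Roquejoffre and Savin \cite{CRS}. In the notation of \cite{Fall}, $\al=2s-1$. Balls are the only bounded smooth sets for which $H$ is constant \cite{CFSW,CFMN}.

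Two perturbative families of periodic solutions are known. Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW} for $N=1$, and Cabr\'e, Fall and Weth \cite{CFW1} for $N\ge2$, found a local branch bifurcating from a cylinder. At the other extreme, Cabr\'e, Fall and Weth \cite{CFW2} constructed arrays of almost round spheres, far apart from each other. These works raise the question of whether the local branch continues globally, and of what its limiting configuration is, see also the survey \cite{FallICM}. Tangent spheres cannot be the answer, because their nonlocal mean curvature is unbounded near the contact points. Periodic solutions have also been obtained by minimization at fixed volume, in the work of D\'avila, del Pino, Dipierro and Valdinoci \cite{DDDV} and of Cabr\'e, Csat\'o and Mas \cite{CCM}. That approach gives no connection between different volumes, and no control on the size of the neck.

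We work in the following class, which allows the topology to change.

\begin{definition}\label{def:D}
Let $L\ge1$. A set of the form \eqref{eq:E} is called \emph{unimodal}, with half period $L$, if $u\ge0$ is even, $2L$-periodic, nonincreasing on $[0,L]$, and $0<\int_0^Lu^N<\infty$. A \emph{Delaunay set} is a unimodal set which is a weak solution of $H(E;\cdot)=h$, for some constant $h=h(E)$.
\end{definition}

Weak solutions are specified in Definition \ref{def:weak}. When $\de E$ is smooth, the notion reduces to the pointwise one. We denote by $\sD$ the space of Delaunay sets with $L=1$, with the distance $|(E\triangle E')\cap\{|x|<1\}|$. It contains the cylinders $Z_R:=\{|z|<R\}$. We put $P:=(1,0)$ and, for $E\in\sD$,
$$
V(E):=\int_0^1u^N\,dx,\qquad d(E):=\dist(P,E^c)-\dist(P,E).
$$
If $d(E)>0$, then $E$ is connected and $d(E)$ is the radius of its neck. If $d(E)<0$, then $E$ is a row of bounded components separated by gaps of length $2|d(E)|$. Finally, $R_*=R_*(N,\al)$ is the radius, defined in \eqref{eq:Rstar}, at which the linearization of $H$ at $Z_R$ annihilates $\cos\pi x$. Our main result reads as follows.

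\begin{theorem}\label{th:main}
Let $N\ge1$ and $\al\in(0,1)$. There exists a connected set $\sC\subset\sD$ with the following properties.
\begin{itemize}
\item[$(i)$] $\sC$ contains $Z_{R_*}$, and no other cylinder.
\item[$(ii)$] On $\sC$, the function $d$ takes every value in $(-1,R_*]$, and $V$ takes every value in $(0,R_*^N]$.
\item[$(iii)$] If $E\in\sC$ and $V(E)\to0$, then $h(E)\to\infty$, $d(E)\to-1$, and $h(E)^{1/\al}E$ converges locally smoothly to a ball.
\end{itemize}
\end{theorem}

In particular, there are nonlocal unduloids with arbitrarily small necks, and there is a Delaunay set with $d=0$. To describe it, we recall from D\'avila, del Pino and Wei \cite{DDW} that, for $m,k\ge1$ with $m+k=n$, there is exactly one $\kappa_{m,k}>0$, depending on $\al$, such that the \emph{nonlocal Lawson cone}
\begin{equation}\label{eq:cone}
C_{m,k}:=\{(x,z)\in\R^m\times\R^k\,:\,|z|<\kappa_{m,k}|x|\}
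\end{equation}
satisfies $H=0$ away from its vertex. The next theorem concerns all Delaunay sets, whether or not they belong to $\sC$.

\begin{theorem}\label{th:shape}
There exists $\overline R=\overline R(N,\al)$ such that every $E\in\sD$ which is not a cylinder satisfies the following.
\begin{itemize}
\item[$(i)$] $h(E)>0$ and $u\le\overline R$.
\item[$(ii)$] $u$ is smooth in $\{u>0\}$, and $u'<0$ in $\{u>0\}\cap(0,1)$.
\item[$(iii)$] If $d(E)\ne0$, then $\de E$ is a $C^\infty$ hypersurface.
\item[$(iv)$] If $d(E)=0$, then $\de E$ is $C^\infty$ except at $P$ and its periodic translates, and $\lambda(E-P)\to C_{1,N}$ as $\lambda\to\infty$. Thus $u(x)/|1-x|\to\kappa_{1,N}$ as $x\to1$.
\end{itemize}
\end{theorem}

\begin{remark}
As usual in global bifurcation theory, we obtain a connected set. We do not prove that $\sC$ is a curve, nor that it contains all the noncylindrical elements of $\sD$.
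\end{remark}

\subsection{Application I: Nonlocal catenoids and Lawson cones}
For $\al$ close to $1$, D\'avila, del Pino and Wei \cite{DDW} constructed by a gluing method a nonlocal catenoid in $\R^3$, as well as a nonlocal minimal surface with two sheets. Both have conical ends. To our knowledge, their existence for a general order has been open. We obtain it in every dimension, and for every Lawson cone.

\begin{theorem}\label{th:cat}
Let $m,k\ge1$, $n=m+k$ and $\al\in(0,1)$. There exists an even function $f\in C^\infty(\R)$ with
\begin{equation}\label{eq:f}
f(0)=1,\qquad f'>0\ \text{ in }(0,\infty),\qquad \lim_{t\to\infty}f(t)/t=\kappa_{m,k},
\end{equation}
such that $F=\{(x,z)\in\R^m\times\R^k:|z|<f(|x|)\}$ satisfies $H(F;\cdot)=0$ on $\de F$.
\end{theorem}

For $m=1$ this is a catenoid, and for $k=1$ it is a hypersurface with two sheets. These two cases describe the change of topology in Theorem \ref{th:main}.

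\begin{theorem}\label{th:neck}
Let $E_j\in\sD$ be noncylindrical, with $d(E_j)\to0$, and let $F_j:=(E_j-P)/|d(E_j)|$.
\begin{itemize}
\item[$(i)$] If $d(E_j)>0$, a subsequence of $F_j$ converges locally smoothly to $\{|z|<f(|x|)\}$, with $f$ as in Theorem \ref{th:cat} for $(m,k)=(1,N)$.
\item[$(ii)$] If $d(E_j)<0$, a subsequence of $F_j$ converges locally smoothly to $\{|x|>f(|z|)\}$, with $f$ as in Theorem \ref{th:cat} for $(m,k)=(N,1)$.
\end{itemize}
\end{theorem}

Some nonlocal Lawson cones have recently been shown to be minimizing \cite{NP,Pal,dPW}, and for those one can look for smooth solutions by minimization, in the spirit of Hardt and Simon \cite{HS}. Many of them are unstable, however, see \cite{DDW,GQWZ}. Theorem \ref{th:cat} requires neither minimality nor stability.

\subsection{Application II: The periodic isoperimetric problem}
Consider the minimization of
\begin{equation}\label{eq:per}
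\mathcal P(E):=\int_{E\cap\{|x|<1\}}\int_{E^c}\frac{dY\,dX}{|X-Y|^{n+\al}}
\end{equation}
among all sets which are $2$-periodic in $x$ and have a given volume per period. It is proved in \cite{CCM} that minimizers exist, that they are unimodal up to a translation, and that their nonlocal mean curvature is constant in the viscosity sense. Whether they are straight cylinders when the volume is large was left open in \cite{DDDV,CCM}.

\begin{theorem}\label{th:iso}
Let $N\ge1$ and $\al\in(0,1)$. Up to a translation, every minimizer of \eqref{eq:per} at fixed volume belongs to $\sD$. For large volume, it is a straight cylinder. For small volume, it is a row of disjoint, smooth and almost round balls.
\end{theorem}

\medskip

Let us describe the proofs. We first regularize the kernel and write the equation as a fixed point problem on a compact convex set of monotone functions. The map is a thresholding operation, as in \cite{CS}, and it does not see changes of topology. The continuation principle of Leray--Schauder and Browder \cite{LS,Br} then yields a continuum of approximate solutions. A small forcing term makes them strictly monotone, hence stable under odd perturbations, and this keeps them away from thin cylinders. For classical minimal hypersurfaces, degree theory was used by White \cite{Wh} to produce solutions asymptotic to cones.

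The main work is to remove the regularization. A monotone profile is a Lipschitz graph in a diagonal direction, so the estimates of Fall \cite{Fall} for Lipschitz graphs of prescribed nonlocal mean curvature apply away from the axis and the symmetry planes. Since these estimates are quantitative, we can use them at every scale to reach the axis and the planes, see Proposition \ref{prop:reg}. The bound on $u$ comes from a nonlocal effect: a wide and thin disc has a larger nonlocal mean curvature at its rim than on its faces, see Lemma \ref{lem:height}.

Section \ref{s:prelim} fixes the notation and proves a compactness lemma. Regularity is the subject of Section \ref{s:reg}, and the a priori estimates that of Section \ref{s:apriori}. All the theorems above are proved in Section \ref{s:proofs}.

\section{Notations and preliminary results}\label{s:prelim}

\subsection{Notations}
The letter $e$ stands for the first coordinate vector of $\R^N$, $\R^m$ or $\R^k$, according to the context. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$ and $\al$. For $\e\ge0$ we put
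\begin{equation}\label{eq:K}
K_\e(X):=(|X|^2+\e^2)^{-\frac{n+\al}2}=c\int_0^\infty \exp(-t\e^2)\exp(-t|X|^2)\,t^{\frac{n+\al}2-1}\,dt,
\end{equation}
and $K:=K_0$. For $\e>0$, the function $H_\e(E;\cdot):=K_\e*(1-2\cdot1_E)$ is smooth on $\R^n$. We set $H_0:=H$ and $h_B:=H(B_1;\cdot)$. Then $H_{\lambda\e}(\lambda E;\lambda X)=\lambda^{-\al}H_\e(E;X)$. If $E$ lies in a half-space $\Pi$ and $X\in\de\Pi$, then $H_\e(E;X)=2\int_{\Pi\setminus E}K_\e(X-Y)\,dY$. In particular,
\begin{equation}\label{eq:ball}
0\le H_\e(B_r;X)\le h_Br^{-\al}\qquad\text{for }X\in\de B_r,\ \e\ge0.
\end{equation}
We will use the classical fact that $x\mapsto\sum_{j\in\Z}\exp(-t(x+2jL)^2)$ is strictly decreasing on $[0,L]$. By \eqref{eq:K}, it implies that
\begin{equation}\label{eq:odd}
\sum_{j\in\Z}\big[K_\e(x-y+2jL,z)-K_\e(x+y+2jL,z)\big]>0\qquad\text{for }x,y\in(0,L),
\end{equation}
and that this sum increases as $\e$ decreases.

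Sets are identified when they differ by a null set, and $\de E$ is the set of points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure. We call $E$ \emph{tame} if
\begin{equation}\label{eq:tame}
|\{Y\in B_r(X):\dist(Y,\de E)<\delta\}|\le C_0\,\delta\,r^{n-1}\qquad\text{for all }X\in\R^n,\ 0<r\le1,\ \delta>0.
\end{equation}
Here $C_0=C_0(n)$ is chosen so that \eqref{eq:tame} holds whenever each unit ball is cut, by at most $2n$ hyperplanes $\{X_i=\mathrm{const}\}$, into pieces on which $1_E$ is monotone in every coordinate. This is possible: in such a piece, and at distance $C\delta$ from its boundary, each line in a suitable diagonal direction meets $\{\dist(\cdot,\de E)<\delta\}$ in a set of length at most $C\delta$. Thus unimodal sets are tame, and so are the sets in
$$
\sM_{m,k}:=\big\{\{|z|<f(|x|)\}\subset\R^m\times\R^k\ :\ f:(0,\infty)\to[0,\infty]\text{ is nondecreasing}\big\}.
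$$
Translations and dilations by a factor $\lambda\ge1$ preserve tameness. We always take the largest open representative of a tame set. Convergence of sets is meant in $L^1_{loc}$, and convergence of boundaries is meant locally in the Hausdorff sense.

Tame sets have uniformly bounded perimeter in unit balls. For $\xi\in C_c^\infty(\R^n;\R^n)$, we define the first variation
$$
\cV_\e(E;\xi):=\int_E\int_{E^c}\Big\{(\Div\xi(X)+\Div\xi(Y))K_\e(X-Y)+(\xi(X)-\xi(Y))\cdot\nabla K_\e(X-Y)\Big\}\,dY\,dX.
$$
The integrand is bounded by $C(\xi)K(X-Y)$, and vanishes unless $X$ or $Y$ is in the support of $\xi$. By \eqref{eq:tame}, the region $|X-Y|<\delta$ contributes at most $C(\xi)\delta^{1-\al}$. Hence $\cV_\e(E;\xi)$ is jointly continuous in $\e\ge0$ and in the tame set $E$. For $\e>0$, the divergence theorem gives
\begin{equation}\label{eq:div}
\cV_\e(E;\xi)=\int_{\de^*E}H_\e(E;\cdot)\,\xi\cdot\nu\,d\sigma,\qquad
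\nabla H_\e(E;X)=2\int_{\de^*E}K_\e(X-Y)\nu(Y)\,d\sigma(Y),
\end{equation}
where $\nu$ is the outer normal on the reduced boundary $\de^*E$.

If an open ball $B$ satisfies $B\subset E^c$, respectively $B\subset E$, then $H(E;X)$ is well defined at $X\in\de B$, possibly infinite, by
\begin{equation}\label{eq:touch}
H(E;X)=-H(B;X)+2\int_{E^c\setminus B}K(X-Y)\,dY,\quad\text{resp.}\quad
H(E;X)=H(B;X)-2\int_{E\setminus B}K(X-Y)\,dY.
\end{equation}

\begin{definition}\label{def:weak}
Let $E$ be tame, $h\in\R$, and let $\Omega\subset\R^n$ be open. We say that $H(E;\cdot)=h$ in $\Omega$ in the \emph{viscosity sense} if, for every open ball $B$ and every $X\in\de B\cap\de E\cap\Omega$, we have $H(E;X)\le h$ when $B\subset E^c$, and $H(E;X)\ge h$ when $B\subset E$. We call $E$ a \emph{weak solution} if this holds in $\R^n$ and
\begin{equation}\label{eq:stat}
\cV_0(E;\xi)=h\int_E\Div\xi\qquad\text{for all }\xi\in C_c^\infty(\R^n;\R^n).
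\end{equation}
\end{definition}

\subsection{Preliminary results}
Besides the results of \cite{CFSW,CFMN,DDW,CCM} recalled in the introduction, we use three known theorems. For $v\in\R^N$ and $t\in\R$, let $\Phi_\e(v,t):=\int_{-t}^tK_\e(v,\tau)\,d\tau$.

\begin{theorem}[{Fall \cite[Theorem 1.5]{Fall}}]\label{th:Fall}
Let $w:\R^N\to\R$ be measurable, with $\|w\|_{C^{0,1}(B_2)}\le c_0$. Suppose that
\begin{equation}\label{eq:graph}
\frac12\iint\Phi_0\big(y-y',w(y)-w(y')\big)(\psi(y)-\psi(y'))\,dy\,dy'=\int g\psi\qquad\text{for all }\psi\in C_c^\infty(B_2).
\end{equation}
If $g\in C^{0,1}(B_2)$, then $w\in C^{2,\beta}(B_1)$ for $\beta\in(0,\al)$. If $g\in C^{l,\beta}(B_2)$, with $l\ge1$ and $\beta\in(0,1-\al)$, then $w\in C^{l+1,\al+\beta}(B_1)$. The norms are bounded in terms of $N,\al,\beta,l,c_0$ and the norm of $g$.
\end{theorem}

The next result is the monotonicity formula of \cite{CRS}, in the version for stationary sets due to Millot, Sire and Wang.

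\begin{theorem}[{\cite[Section 6]{MSW}}]\label{th:mono}
Let $F$ be tame and satisfy \eqref{eq:stat} with $h=0$. Put $U(X,t):=t^\al H_t(F;X)$ for $t>0$. Then
$$
\Theta_F(r):=r^{\al-n}\int_{\{|X|^2+t^2<r^2,\ t>0\}}t^{1-\al}|\nabla U|^2\,dX\,dt
$$
is nondecreasing in $r$. If it is constant, then $F$ is a cone with vertex at $0$.
\end{theorem}

We note that $|\nabla U|\le Ct^{\al-1}(t+\dist(X,\de F))^{-\al}$. For $\al<\beta<\min(1,2\al)$, the integrand is therefore at most $Ct^{\beta-\al-1}\dist(X,\de F)^{-\beta}$. By \eqref{eq:tame}, the map $F\mapsto\Theta_F(r)$ is thus bounded and continuous on tame sets, for each $r$.

\begin{theorem}[\cite{LS,Br}]\label{th:Browder}
Let $\cX$ be a nonempty compact convex subset of a Banach space, and let $T:[a,b]\times\cX\to\cX$ be continuous. Then $\{(\lambda,\chi):T(\lambda,\chi)=\chi\}$ contains a compact connected set which meets both $\{a\}\times\cX$ and $\{b\}\times\cX$.
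\end{theorem}

The following lemma will be used throughout. It says in particular that solutions cannot develop thin sheets or thin needles.

\begin{lemma}\label{lem:comp}
Let $0\le\e_j\to0$, let $h_j$ be continuous functions converging locally uniformly to a constant $h$, and let $\Omega\subset\R^n$ be open. Let $E_j$ be tame sets such that, for each open $\Omega'\subset\subset\Omega$ and all large $j$,
$$
H_{\e_j}(E_j;\cdot)=h_j\qquad\text{on }\de E_j\cap\Omega'.
$$
If $\e_j=0$, we assume that $h_j$ is constant and understand this in the viscosity sense. Then, along a subsequence, $E_j$ converges to a tame set $E$, $\de E_j\to\de E$ in $\Omega$, and $H(E;\cdot)=h$ in $\Omega$ in the viscosity sense.

If moreover $\Omega=\R^n$, and $E_j$ is a weak solution whenever $\e_j=0$, then $E$ is a weak solution.
\end{lemma}

\begin{proof}
Along a subsequence, $E_j\to E$ and $\de E_j$ converges to a closed set $\Sigma\supset\de E$, possibly empty. The bound \eqref{eq:tame} passes to $\Sigma$. So $E$ is tame and $|\Sigma|=0$.

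Let $B\subset E^c$ be an open ball disjoint from $\Sigma$, and let $X\in\de B\cap\Sigma\cap\Omega$. Shrinking $B$, we may assume that $\overline B\cap\Sigma=\{X\}$. Let $B^j$ be the largest ball concentric with $B$ and disjoint from $\de E_j$, and let $X_j\in\de B^j\cap\de E_j$. Then $B^j\to B$, $X_j\to X$, and $B^j\subset E_j^c$ for large $j$. By the equation and \eqref{eq:ball},
$$
2\int_{E_j^c\setminus B^j}K_{\e_j}(X_j-Y)\,dY\le h_j(X_j)+H(B^j;X_j).
$$
Fatou's lemma and \eqref{eq:touch} give $H(E;X)\le h$. In the same way, $H(E;X)\ge h$ if $B\subset E$.

Suppose that $X_0\in(\Sigma\cap\Omega)\setminus\de E$. Take $Y\notin\Sigma$ very close to $X_0$, and let $B$ be the largest ball centred at $Y$ and disjoint from $\Sigma$. It touches $\Sigma$ at a point $X$ near which $1_E$ is constant. The integral in \eqref{eq:touch} then diverges, contrary to what we have just proved. Hence $\Sigma\cap\Omega=\de E\cap\Omega$, and the first part follows.

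For the second part, \eqref{eq:div} or \eqref{eq:stat}, together with the perimeter bound, give $\cV_{\e_j}(E_j;\xi)\to h\int_E\Div\xi$. We conclude by the continuity of $\cV$.
\end{proof}

\section{Regularity of monotone solutions}\label{s:reg}

We first localize Theorem \ref{th:Fall}.

\begin{lemma}\label{lem:graph}
Let $E$ be a weak solution with $|h|\le1$. Suppose that, in some orthonormal coordinates, $E$ coincides in $B_1$ with $G=\{(y,t):t<w(y)\}$, where $w:\R^N\to\R$ is $\Lambda$-Lipschitz and $w(0)=0$. Let $r=1/(8+8\Lambda)$. Then, for every $l$,
$$
\|w\|_{C^l(\{|y|<r\})}\le C(n,\al,\Lambda,l).
$$
Moreover, as $\e\to0$, the functions $y\mapsto H_\e(E;(y,w(y)))$ converge to $h$ in $C^1$ near $0$.
\end{lemma}

\begin{proof}
The graph of $w$ over $\{|y|<4r\}$ lies in $B_{1/2}$. The functions $g_\e:=2K_\e*(1_G-1_E)$ are bounded in $C^l(B_{1/2})$ for every $l$, and converge there to $g_0$ with all derivatives. Integrating in $t$, we get
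\begin{equation}\label{eq:Hgraph}
H_\e(E;(y,w(y)))=\int_{\R^N}\Phi_\e\big(v,w(y)-w(y+v)\big)\,dv+g_\e(y,w(y)).
\end{equation}
Let $\psi\in C_c^\infty(\{|y|<4r\})$. We apply \eqref{eq:div} to $\xi=(0,\psi(y)\zeta(X))$, where $\zeta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. We then symmetrize the double integral and let $\e\to0$, which is allowed because $|\Phi_\e(v,w(y)-w(y+v))|\le2\Lambda|v|^{-N-\al}$. By \eqref{eq:stat}, we obtain \eqref{eq:graph} in $\{|y|<4r\}$, with $g(y)=h-g_0(y,w(y))$. This function is as smooth as $w$, so the estimate follows by scaling and iterating Theorem \ref{th:Fall}.

For the last assertion, we may pass to a smaller ball and assume that $w\in C_c^\infty(\R^N)$. Add the contributions of $v$ and $-v$ in \eqref{eq:Hgraph}. The resulting integrand and its $y$-derivatives are bounded by $C(w)|v|^{-n-\al}\min(1,|v|^2)$, which is integrable on $\R^N$. Hence \eqref{eq:Hgraph} converges in $C^1$ near $0$, and the limit is $h$ by \eqref{eq:graph}.
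\end{proof}

The main result of this section holds up to the fixed point sets of the symmetries, except at their intersection.

\begin{proposition}\label{prop:reg}
Let $E\subset\R^m\times\R^k$ be a weak solution with $|h|\le1$, and let $X_0=(x_0,z_0)\in\de E$ with $|X_0|\ge4$. Suppose that $1_E(x,z)=\chi(|x|,|z|)$ in $B_1(X_0)$, where $\chi:(0,\infty)^2\to\{0,1\}$ is monotone in each variable. Then, in $B_c(X_0)$ and in suitable orthonormal coordinates centred at $X_0$, the set $E$ is the subgraph of a function whose $C^l$ norm is at most $C(n,\al,l)$, for every $l$.
\end{proposition}

\begin{proof}
Exchanging the factors and passing to $E^c$ if necessary, we may assume that $|z_0|\ge2$ and that $E=\{|z|<f(|x|)\}$ in $B_1(X_0)$, with $f:(0,\infty)\to[0,\infty]$ monotone. Let $b_0:=f(0+)$. Let $\gamma$ be the graph of $f$ in the plane $(a,b)=(|x|,|z|)$, completed by vertical segments at the jumps.

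\smallskip\noindent
\textbf{Step 1: Points with $x\ne0$.} Let $X=(x,z)\in\de E\cap B_{1/2}(X_0)$ and $t:=\min(|x|,1)>0$. For one choice of the sign, $1_E$ is nonincreasing in $B_{t/4}(X)$ along every direction within distance $1/2$ of $(\pm x/|x|,z/|z|)/\sqrt2$. Thus $E$ is a Lipschitz subgraph in this ball, with a universal constant. By Lemma \ref{lem:graph} and scaling, the desired estimates hold at scale $t$ around $X$. In particular, $\gamma$ is smooth near $(|x|,|z|)$, with curvature at most $C/t$.

\smallskip\noindent
\textbf{Step 2: Points with $x=0$.} Let $X_1=(0,\bar z)\in\de E$ with $|X_1-X_0|\le1/4$, so that $|\bar z|=b_0$. Let $G:=\{|z|<b_0\}$. Since $f$ is monotone, either $E\subset G$ or $E\supset G$ in $B_1(X_0)$. In both cases a small ball touches $\de E$ at $X_1$. The corresponding viscosity inequality, together with $|H(G;X_1)|\le C$, gives
\begin{equation}\label{eq:flat}
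\int_{(E\triangle G)\cap B_{1/2}(X_1)}K(X_1-Y)\,dY\le C.
\end{equation}
Let $(a,b)\in\gamma$ be at distance $t\le1/20$ from $(0,b_0)$. By monotonicity, $E\triangle G$ contains all the points of $B_{4t}(X_1)$ with $|x|>t$ and with $|z|$ strictly between $b$ and $b_0$. These points form a set of measure at least $ct^{n-1}|b-b_0|$. So \eqref{eq:flat} yields
$$
|b-b_0|\le Ct^{1+\al}.
$$
For $t\le c$ we get $a\ge t/2$. By Step 1, the curvature of $\gamma$ is then at most $C/t$ on an arc of length $ct$ around $(a,b)$. Interpolating between these two bounds, we find that the derivative of $b$ with respect to arclength is at most $Ct^{\al/2}$ in absolute value. Hence $f$ is $1$-Lipschitz on $(0,c)$, and $E$ is a uniformly Lipschitz subgraph near $X_1$, in the direction $(0,\bar z)$. By Lemma \ref{lem:graph}, the desired estimates hold in $B_{2c_1}(X_1)$, for some $c_1=c_1(n,\al)\le1/4$.

\smallskip\noindent
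\textbf{Step 3: Conclusion.} It remains to find $c_2=c_2(n,\al)>0$ such that $|x_0|<c_2$ implies $||z_0|-b_0|<c_1$. Indeed, Step 1 applies if $|x_0|\ge c_2$, and otherwise Step 2 applies with $\bar z=b_0z_0/|z_0|$.

If there is no such $c_2$, we have a sequence of counterexamples with $0<|x_0|\to0$ and $||z_0|-b_0|\ge c_1$. Let $b'$ lie between $|z_0|$ and $b_0$, at distance $c_1/2$ from $|z_0|$. By monotonicity, there is a point $X'=(x',b'z_0/|z_0|)\in\de E$ with $|x'|\le|x_0|$, and $1_E$ is constant in $B_{c_1/2}(X')\cap\{|x|>|x_0|\}$. The sets $E-X'$ have the origin on their boundary, but their limits do not. This contradicts Lemma \ref{lem:comp}.
\end{proof}

After a dilation, Proposition \ref{prop:reg} applies for any $h$ and at any point $X_0\neq0$. When it applies uniformly along a convergent sequence of weak solutions, the convergence is smooth.

\begin{lemma}\label{lem:strict}
Let $E$ be a weak solution which is smooth near $X\in\de E$, and suppose that $1_E$ is even and not constant as a function of the coordinate $X_i$. Assume that either $X_i>0$ and $1_E$ is monotone in this coordinate on $(0,\infty)$, or $0<X_i<L$ and $1_E$ is $2L$-periodic and monotone on $(0,L)$ in this coordinate. Then $\nu_i(X)\ne0$.
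\end{lemma}

\begin{proof}
In the first case, let $\overline Y$ be the reflection of $Y$ across $\{Y_i=0\}$. By \eqref{eq:div},
$$
|\de_iH_\e(E;X)|=2\int_{\de^*E\cap\{Y_i>0\}}\big[K_\e(X-Y)-K_\e(X-\overline Y)\big]\,|\nu_i(Y)|\,d\sigma(Y).
$$
This is positive and, by \eqref{eq:K}, it increases as $\e$ decreases. The same is true in the second case, by \eqref{eq:odd}. If $\nu_i(X)=0$, then $\de_i$ is a tangential derivative at $X$, and $\de_iH_\e(E;X)\to0$ by Lemma \ref{lem:graph}. This is a contradiction.
\end{proof}

We can now describe the entire monotone solutions.

\begin{proposition}\label{prop:entire}
Let $F\in\sM_{m,k}$ be a weak solution with $h=0$ and $\de F\neq\emptyset$.
\begin{itemize}
\item[$(i)$] $\lambda F\to C_{m,k}$ as $\lambda\to0$.
\item[$(ii)$] If $0\in\de F$, then $F=C_{m,k}$.
\item[$(iii)$] If $0\in F$ and $\dist(0,\de F)=1$, then $F$ is as in Theorem \ref{th:cat}.
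\end{itemize}
\end{proposition}

\begin{proof}
All dilations of $F$ belong to $\sM_{m,k}$, so they are tame, and $\Theta_F(r)=\Theta_{F/r}(1)$ is bounded. By Lemma \ref{lem:comp}, any sequence $\lambda_jF$ with $\lambda_j\to0$ subconverges to a weak solution $G\in\sM_{m,k}$ with $0\in\de G$. Since $\Theta_G\equiv\Theta_F(\infty)$, Theorem \ref{th:mono} shows that $G=\{|z|<\kappa|x|\}$ for some $\kappa\in[0,\infty]$. As $0\in\de G$, we have $0<\kappa<\infty$. The uniqueness in \eqref{eq:cone} gives $(i)$.

If $0\in\de F$, the same argument applies as $\lambda\to\infty$. Thus $\Theta_F(0+)=\Theta_F(\infty)$, and $F$ is itself a cone. This proves $(ii)$.

In case $(iii)$ we have $F=\{|z|<f(|x|)\}$ with $f(0+)=1$. By $(i)$, the monotone function $f$ is finite and $f(t)/t\to\kappa_{m,k}$. By Proposition \ref{prop:reg}, $\de F$ is smooth. Lemma \ref{lem:strict}, applied to the coordinate $z_1$, shows that $x\mapsto f(|x|)$ is smooth. Applied to $x_1$, it shows that $f'>0$ in $(0,\infty)$.
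\end{proof}

\section{A priori estimates}\label{s:apriori}

For a unimodal set $E$, we write
$$
R:=u(0+),\qquad\rho:=u(L-),\qquad\ell(r):=|\{x\in(0,L):u(x)>r\}|.
$$
Note that $(\ell(r),re)\in\de E$ for $\rho<r<R$.

\subsection{The height estimate}
In the next lemma, only an inequality is assumed at the top of $E$. This will allow us to remove an obstacle in Section \ref{s:proofs}.

\begin{lemma}\label{lem:height}
There exists $C_1=C_1(N,\al)$ with the following property. Let $E$ be unimodal, with $L=1$ and $R<\infty$. Suppose that $H(E;\cdot)=h$ in $\{|z|<R\}$ in the viscosity sense, and that
\begin{equation}\label{eq:top}
h\ge2\int_{\{z_1<R\}\setminus E}K\big(X-(0,Re)\big)\,dX.
\end{equation}
Then $h>0$ and $R-\rho\le C_1\min(1,h^{-1/\al})$.
\end{lemma}

\begin{proof}
Since $E\subset Z_R$, \eqref{eq:top} gives $h>0$. Suppose that the estimate fails. After dilating by $\max(1,h^{1/\al})$, we have unimodal sets $E_j$, with half periods $L_j$, which satisfy the equation and \eqref{eq:top}, and such that
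$$
\min(L_j,h_j^{-1/\al})=1,\qquad R_j-\rho_j\to\infty.
$$
We may assume that $h_j\to h\in[0,1]$ and $L_j\to L\in[1,\infty]$. We may also assume that the nondecreasing functions $m_j(t):=\ell_j(R_j-t)$ converge pointwise on $(0,\infty)$ to a function $m$. Let $\ell_\infty:=\sup m\in[0,L]$. Choose $t_j\to\infty$ so slowly that $2t_j<R_j-\rho_j$, and that both $m_j(t_j/2)$ and $m_j(2t_j)$ tend to $\ell_\infty$. Put $Y_j:=(0,(R_j-t_j)e)$.

Suppose first that $\ell_\infty=\infty$. Then $L=\infty$, so $h_j=1$ for large $j$. Moreover $E_j$ contains a ball $B_{r_j}(Y_j)$, with $r_j\to\infty$ and $r_j\le t_j/2$. We move this ball in the $x$ direction. Since it stays in $\{\rho_j<|z|<R_j\}$, it eventually touches $\de E_j$ from inside, at a point where the equation holds. This gives $1\le h_Br_j^{-\al}$, which is absurd.

Hence $\ell_\infty<\infty$, and the sets $E_j-Y_j$ converge to the union of slabs
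$$
S:=\{(x,z):\dist(x,2L\Z)<\ell_\infty\},
$$
where $2L\Z$ means $\{0\}$ if $L=\infty$. They satisfy the equation in $B_{t_j}$, and their boundaries contain $(m_j(t_j),0)$. By Lemma \ref{lem:comp}, $X_\infty:=(\ell_\infty,0)\in\de S$, so that $0<\ell_\infty<L$, and $H(S;X_\infty)=h$. Let
$$
J:=\{x>0:\dist(x,2L\Z)>\ell_\infty\},\qquad \bar K(x):=\int_{\R^N}K(x,z)\,dz=c|x|^{-1-\al}.
$$
Comparing $S$ with the half-space $\{x<\ell_\infty\}$, we find that
$$
h=H(S;X_\infty)\le2\int_{\{x<\ell_\infty\}\setminus S}K(X-X_\infty)\,dX=2\int_J\bar K(x+\ell_\infty)\,dx.
$$
On the other hand $m\le\ell_\infty$, so every point outside $\overline S$ lies outside $E_j-(0,R_je)$ for large $j$. Thus \eqref{eq:top} and Fatou's lemma give
$$
h\ge2\int_{\{z_1<0\}\setminus S}K(X)\,dX=2\int_J\bar K(x)\,dx.
$$
These two inequalities are incompatible, since $|J|>0$, $\ell_\infty>0$ and $\bar K$ is strictly decreasing on $(0,\infty)$.
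\end{proof}

\begin{corollary}\label{cor:basic}
Let $E\in\sD$. Then $R<\infty$, \eqref{eq:top} holds, and
\begin{equation}\label{eq:R}
h>0,\qquad R-\rho\le C_1,\qquad R\le Ch^{-1/\al}.
\end{equation}
The boundary $\de E$ is smooth, except possibly at $P$ and its periodic translates, and $u$ is smooth in $\{u>0\}$. If $E$ is not a cylinder, then $u'<0$ in $\{u>0\}\cap(0,1)$.
\end{corollary}

\begin{proof}
Since $V(E)<\infty$, we have $\ell(r)\to0$ as $r\to\infty$. If $R=\infty$, the sets $E-(0,re)$ converge to $\emptyset$ while their boundaries contain $(\ell(r),0)$. This contradicts Lemma \ref{lem:comp}. So $R<\infty$, and \eqref{eq:top} is the viscosity inequality at $(0,Re)$. If $\rho>0$, the ball $B_\rho(P)$ touches $\de E$ from inside, whence $h\le h_B\rho^{-\al}$. Now \eqref{eq:R} follows from Lemma \ref{lem:height}.

A unimodal set contains a neighborhood of the origin. The remaining assertions therefore follow from Proposition \ref{prop:reg}, applied with centre $0$ or $P$, and from Lemma \ref{lem:strict}.
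\end{proof}

\subsection{Stability under odd perturbations}
Let $E$ be unimodal, with $u$ bounded. For $\e\ge0$ we define
\begin{align*}
A_{u,\e}(x,y)&:=(u(x)u(y))^{N-1}\iint_{S^{N-1}\times S^{N-1}}K_\e\big(x-y,u(x)\theta-u(y)\theta'\big)\,d\theta\,d\theta',\\
D_{u,\e}(x,y)&:=(u(x)u(y))^{N-1}\iint_{S^{N-1}\times S^{N-1}}(1-\theta\cdot\theta')K_\e\big(x-y,u(x)\theta-u(y)\theta'\big)\,d\theta\,d\theta'.
\end{align*}
If $N=1$, then $d\theta$ is the counting measure and $u^0$ means $1_{\{u>0\}}$. For odd $2L$-periodic functions $g$, we set
$$
Q_{u,\e}(g):=\int_0^L\!\!\int_\R\Big\{\frac12A_{u,\e}(x,y)(g(x)-g(y))^2-D_{u,\e}(x,y)g(x)^2\Big\}\,dy\,dx.
$$
We call $g$ \emph{admissible} if its restriction to $(0,L)$ belongs to $C_c^\infty((0,L)\cap\{u>0\})$.

When $u\equiv r$ and $\e=0$, we write $A_r(x-y)$, $D_r(x-y)$ and $Q_r$. The functions $\min(1,t^2)A_r(t)$ and $D_r(t)$ are integrable, because $\al<1$, while $A_r$ is not. From the identity
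\begin{equation}\label{eq:dist}
|u(x)\theta-u(y)\theta'|^2=(u(x)-u(y))^2+u(x)u(y)|\theta-\theta'|^2
\end{equation}
we obtain, if $u\le M$,
\begin{equation}\label{eq:dom}
\begin{aligned}
&A_{u,\e}\le CA_r,\quad D_{u,\e}\le CD_r&&\text{wherever }u(x),u(y)\in[r/2,2r],\\
&A_{u,\e}+D_{u,\e}\le C(M)|x-y|^{-n-\al}&&\text{everywhere.}
\end{aligned}
\end{equation}
The next lemma is a version of the familiar principle that monotone solutions are stable.

\begin{lemma}\label{lem:stable}
\begin{itemize}
\item[$(i)$] Let $\e>0$. Suppose that $u$ is smooth and positive, $u'<0$ in $(0,L)$, and $x\mapsto H_\e(E;(x,u(x)e))$ is nonincreasing in $(0,L)$. Then $Q_{u,\e}(g)\ge0$ for every admissible $g$.
\item[$(ii)$] Let $E$ be a noncylindrical element of $\sD$, dilated by a factor $L\ge1$. Then $Q_{u,0}(g)\ge0$ for every admissible $g$. If $\rho>0$, then $Q_{u,0}(u')=0$.
\end{itemize}
\end{lemma}

\begin{proof}
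Let $\e>0$ and $p:=-u'$. In both cases $p>0$ in $I:=(0,L)\cap\{u>0\}$. Up to a negligible set, $\de E$ is parametrized by $(y,u(y)\theta')$, and $\nu\,d\sigma=(p(y),\theta')u(y)^{N-1}dy\,d\theta'$. We take the scalar product of the second identity in \eqref{eq:div}, at $X=(x,u(x)\theta)$, with the tangent vector $(1,-p(x)\theta)$, and we integrate in $\theta$. Dropping the subscripts, we get for $x\in I$
$$
\int_\R A(x,y)(p(x)-p(y))\,dy-p(x)\int_\R D(x,y)\,dy=\eta_\e(x),
$$
where
$$
\eta_\e(x):=-\frac{|S^{N-1}|}2u(x)^{N-1}\frac d{dx}H_\e(E;(x,u(x)e)).
$$
Let $W(x):=\int_\R(A-D)(x,y)\,dy$ and $A^o(x,y):=\sum_{j\in\Z}[A(x,y+2jL)-A(x,-y+2jL)]$. The kernel $A^o$ is symmetric, and it is nonnegative on $I\times I$ by \eqref{eq:odd}. Since $p$ and $g$ are odd and periodic, we have
$$
W(x)p(x)-\int_IA^o(x,y)p(y)\,dy=\eta_\e(x),\qquad Q_{u,\e}(g)=\int_IWg^2-\iint_{I\times I}A^o(x,y)g(x)g(y)\,dx\,dy.
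$$
Using $2g(x)g(y)\le g(x)^2p(y)/p(x)+g(y)^2p(x)/p(y)$, we deduce that
$$
Q_{u,\e}(g)\ge\int_I\eta_\e\frac{g^2}p,\qquad\text{and that}\qquad Q_{u,\e}(p)=\int_I\eta_\e\,p\quad\text{if }\rho>0.
$$
In case $(i)$, $\eta_\e\ge0$. In case $(ii)$, Lemma \ref{lem:graph} shows that $\eta_\e\to0$ locally uniformly in $\{u>0\}$. We conclude by monotone convergence in each of the two terms of $Q_{u,\e}$.
\end{proof}

We now compute $Q_r$. Let
$$
\mu(\omega):=\int_\R A_1(t)(1-\cos\omega t)\,dt,\qquad\mu_0:=\int_\R D_1(t)\,dt\in(0,\infty).
$$
By \eqref{eq:K}, $A_1$ is a positive superposition of centred Gaussians. Hence $\mu$ is strictly increasing on $[0,\infty)$. It is continuous, with $\mu(0)=0$ and $\mu(\infty)=\int A_1=\infty$. We define $R_*>0$ by
\begin{equation}\label{eq:Rstar}
\mu(\pi R_*)=\mu_0.
\end{equation}
For $L=1$ and $g=\sum_{l\ge1}g_l\sin(\pi lx)$, scaling gives
\begin{equation}\label{eq:Qr}
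Q_r(g)=\frac12r^{N-2-\al}\sum_{l\ge1}\big(\mu(\pi lr)-\mu_0\big)g_l^2.
\end{equation}

\begin{lemma}\label{lem:cyl}
Let $L=1$.
\begin{itemize}
\item[$(i)$] Let $0\le\e_j\to0$, and let $u_j$ converge uniformly to a constant $r>0$. If $Q_{u_j,\e_j}(g)\ge0$ for all admissible $g$, then $r\ge R_*$.
\item[$(ii)$] Let $E_j\in\sD$ be noncylindrical, with $\inf_j\rho_j>0$ and $\|u_j'\|_{L^\infty}\to0$. Then $\limsup R_j\le R_*$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ By \eqref{eq:dom} and dominated convergence, $Q_r(g)\ge0$ for all admissible $g$. Since $\mu(\omega)\le C(1+\omega^2)$, the form $Q_r$ is continuous on $H_0^1(0,1)$. We may thus take $g=\sin\pi x$ in \eqref{eq:Qr}.

$(ii)$ By \eqref{eq:dist}, we have $A_{u_j,0}=(1+o(1))A_{R_j}$ and $D_{u_j,0}=(1+o(1))D_{R_j}$, uniformly on $\R^2$. The function $u_j'$ is odd and nonzero, and $Q_{u_j,0}(u_j')=0$. Expanding the two terms as in \eqref{eq:Qr}, we get $\mu(\pi R_j)\le(1+o(1))\mu_0$.
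\end{proof}

\subsection{Compactness}
Let $\sD^*$ consist of the noncylindrical elements of $\sD$, together with $Z_{R_*}$.

\begin{proposition}\label{prop:compact}
\begin{itemize}
\item[$(i)$] There exists $\overline R=\overline R(N,\al)$ such that $R\le\overline R$ on $\sD^*$.
\item[$(ii)$] For every $V_0>0$, the set $\{E\in\sD^*:V(E)\ge V_0\}$ is compact. The function $d$ is continuous on $\sD^*$.
\item[$(iii)$] If $E_j\in\sD^*$ and $V(E_j)\to0$, then $h_j\to\infty$, $d(E_j)\to-1$, and $h_j^{1/\al}E_j$ converges locally smoothly to the ball of radius $h_B^{1/\al}$ centred at $0$.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ Suppose that $R_j\to\infty$. By \eqref{eq:R}, $R_j-\rho_j\le C_1$ and $h_j\to0$. By \eqref{eq:top}, the sets $E_j-(0,R_je)$ converge to the half-space $\{z_1<0\}$. The convergence is locally smooth, by Lemma \ref{lem:comp} and Proposition \ref{prop:reg}. Hence $\|u_j'\|_{L^\infty}\to0$, which contradicts Lemma \ref{lem:cyl}$(ii)$.

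$(ii)$ Let $E_j\in\sD^*$ be noncylindrical, with $V(E_j)\ge V_0$. Then $R_j^N\ge V_0$, so $h_j$ is bounded by \eqref{eq:R}. By $(i)$ and Lemma \ref{lem:comp}, a subsequence converges to some $E\in\sD$, and $\de E_j\to\de E$. In particular $d(E_j)\to d(E)$. If $E=Z_r$, then $u_j\to r$ in $C^1$ by Proposition \ref{prop:reg}. Lemmas \ref{lem:stable} and \ref{lem:cyl} then give $r=R_*$. Thus $E\in\sD^*$.

$(iii)$ We have $E_j\to\emptyset$, while the points $(0,R_je)\in\de E_j$ stay bounded. By Lemma \ref{lem:comp}, this forces $h_j\to\infty$. We now replace $E_j$ by $h_j^{1/\al}E_j$. The new sets have $h=1$, half periods $L_j\to\infty$, and $u_j\le C$ by \eqref{eq:R}. Along a subsequence they converge, together with their boundaries, to a weak solution $E=\{|z|<u(x)\}$, where $u$ is bounded, even and nonincreasing on $[0,\infty)$. Since $\de E\neq\emptyset$, the set $E$ is nonempty, and so it contains a neighborhood of the origin. By Proposition \ref{prop:reg}, $\de E$ is smooth and the convergence is locally smooth.

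We claim that $E$ is bounded. If not, $u>0$ everywhere. Let $r:=\lim_{x\to\infty}u(x)$. Lemma \ref{lem:comp}, applied to translates of $E$ along the axis, shows that $r>0$. Choose $x_j\to\infty$ so slowly that $2x_j<L_j$ and $u_j\to r$ uniformly on $[x_j/2,2x_j]$. Since $\mu(0)=0<\mu_0$, a sufficiently wide bump function $g\in C_c^\infty(\R)$ satisfies
$$
q:=\iint_{\R^2}\Big\{\frac12A_r(x-y)(g(x)-g(y))^2-D_r(x-y)g(x)^2\Big\}\,dx\,dy<0.
$$
Let $g_j$ be the odd $2L_j$-periodic function which equals $g(\cdot-x_j)$ on $(0,L_j)$. It is admissible for large $j$. By \eqref{eq:dom}, the pairs with $|x-y|>x_j/4$ contribute $o(1)$ to $Q_{u_j,0}(g_j)$, and dominated convergence applies to the remaining ones. So $Q_{u_j,0}(g_j)\to q<0$, contrary to Lemma \ref{lem:stable}$(ii)$.

Thus $E$ is bounded and smooth, with $H=1$. By \cite{CFSW,CFMN}, it is the ball in the statement, and so the whole sequence converges. Since $\de E_j\to\de E$ and $u_j$ is monotone, $u_j$ vanishes on $[C,L_j]$ for large $j$. In the original scale, this says that $d(E_j)\to-1$.
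\end{proof}

\section{Proof of the main results}\label{s:proofs}

We apply Theorem \ref{th:Browder} in the space $L^1(\R^n,\exp(-|X|)dX)$. In both applications, $\cX$ is a closed convex set of monotone functions with values in $[0,1]$. It is bounded in $BV_{loc}$, and therefore compact. We use the fact that convolution with $K_\e$ preserves radial monotonicity in a group of variables. By \eqref{eq:odd}, it also preserves the class of functions which are even, $2$-periodic and nonincreasing on $[0,1]$ in the variable $x$.

\subsection{Proof of Theorem \ref{th:main}}
Fix $0<V_0<R_*^N$ and $V_1>\overline R^N$, and let
$$
M:=(2V_1)^{1/N}+C_1+3.
$$

\noindent
\textbf{Step 1: A continuum of approximate solutions.} Let $\cX$ be the set of functions $\chi=\chi(x,|z|)$, with values in $[0,1]$, which vanish for $|z|>M$, are nonincreasing in $|z|$, and are even, $2$-periodic and nonincreasing on $[0,1]$ in $x$. For $\e\in(0,1)$ and $\chi\in\cX$, put
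$$
\Psi_\chi(x,z):=K_\e*(1-2\chi)(x,z)-\e\cos\pi x.
$$
This function is smooth and nondecreasing in $|z|$, and $\de_x\Psi_\chi>0$ for $0<x<1$. Its level sets are therefore null. Hence, for $V\in[V_0,V_1]$, there is a unique unimodal set of the form
\begin{equation}\label{eq:approx}
E=\{\Psi_\chi<h\}\cap Z_M,\qquad h\in\R,
\end{equation}
with $V(E)=V$. We let $T(V,\chi):=1_E\in\cX$. The map $T$ is continuous, because $\Psi_\chi$ depends continuously on $\chi$, locally uniformly, and has null level sets.

Theorem \ref{th:Browder} gives a compact connected family $\sS_\e\subset\cX$ of unimodal sets, on which $V$ ranges over $[V_0,V_1]$, and which satisfy \eqref{eq:approx} with $\chi=1_E$. In particular, each $E\in\sS_\e$ satisfies
\begin{equation}\label{eq:forced}
H_\e(E;\cdot)=h+\e\cos\pi x\ \text{ on }\de E\cap Z_M,\qquad H_\e(E;\cdot)\le h+\e\ \text{ on }\overline E.
\end{equation}
By Blaschke's selection theorem, along a sequence $\e_j\to0$, the families $\sS_{\e_j}$ converge in the Hausdorff distance of $\cX$ to a compact connected family $\sS$ of unimodal sets. The range of $V$ on $\sS$ is again $[V_0,V_1]$.

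\smallskip\noindent
\textbf{Step 2: $\sS\subset\sD$.} Let $E\in\sS$ and let $E_j\in\sS_{\e_j}$ converge to $E$. We denote by $h_j$ the constants in \eqref{eq:forced}. Evaluating \eqref{eq:forced} at $(0,R_je)$, we get
\begin{equation}\label{eq:topj}
h_j+\e_j\ge2\int_{\{z_1<R_j\}\setminus E_j}K_{\e_j}\big(X-(0,R_je)\big)\,dX\ge0.
\end{equation}
To bound $h_j$ from above, note that $V_0\le xM^N+u_j(x)^N$ for $x\in(0,1)$. So $E_j$ contains a ball $B_r$, with $r\in(0,1)$ independent of $j$. On the other hand $u_j(1/2)^N\le2V_1$, so $(1/2,(M-2)e)\notin E_j$. Move the centre of the ball along the segment from $0$ to this point. The ball touches $\de E_j$ from inside at some point of $Z_M$, and \eqref{eq:forced} and \eqref{eq:ball} give $h_j\le h_Br^{-\al}+1$.

Passing to a subsequence, $h_j\to h$ and $R_j\to R'\ge R$. By Lemma \ref{lem:comp}, $H(E;\cdot)=h$ in $Z_M$ in the viscosity sense. By \eqref{eq:topj} and Fatou's lemma, \eqref{eq:top} holds with $R'$ in place of $R$. This forces $R'=R$, since otherwise the integral would diverge. Lemma \ref{lem:height} now gives
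$$
R\le\rho+C_1\le V_1^{1/N}+C_1<M.
$$
Hence $R_j<M$ for large $j$, and the equality in \eqref{eq:forced} holds on all of $\de E_j$. Lemma \ref{lem:comp}, with $\Omega=\R^n$, shows that $E\in\sD$ and $\de E_j\to\de E$.

\smallskip\noindent
\textbf{Step 3: $\sS$ contains no cylinder $Z_r$ with $r<R_*$.} Suppose that $E=Z_r$ in Step 2. Then $u_j\to r$ uniformly, so $0<u_j<M$ for large $j$. As in the proof of Lemma \ref{lem:strict}, the radial derivative of $H_{\e_j}(E_j;\cdot)$ is positive for $z\ne0$. By \eqref{eq:approx} and the implicit function theorem, $u_j$ is smooth and $u_j'<0$ in $(0,1)$. In view of \eqref{eq:forced}, Lemma \ref{lem:stable}$(i)$ applies. Lemma \ref{lem:cyl}$(i)$ then yields $r\ge R_*$.

\smallskip\noindent
\textbf{Step 4: Conclusion.} By Steps 2 and 3, $\sS$ lies in the union of $\sD^*$ and $\mathscr Z:=\{Z_r:r\ge R_*\}$. Both sets are closed in $\sD$, the first one by Proposition \ref{prop:compact}$(ii)$, and they meet only at $Z_{R_*}$. The map which is the identity on $\sD^*$ and sends $\mathscr Z$ to $Z_{R_*}$ is therefore continuous. The image of $\sS$ is a connected subset of $\sD^*$. It contains a set with $V=V_0$, because $V_0<R_*^N$. It also contains $Z_{R_*}$, because an element of $\sS$ with $V=V_1>\overline R^N$ must lie in $\mathscr Z$.

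Let $\sC$ be the connected component of $Z_{R_*}$ in $\sD^*$. Then $(i)$ holds by definition, and $(iii)$ is Proposition \ref{prop:compact}$(iii)$. We have shown that $V$ takes every value $V_0\in(0,R_*^N]$ on $\sC$. Finally, $d$ is continuous on $\sC$, equals $R_*$ at $Z_{R_*}$, and tends to $-1$ as $V\to0$. This proves $(ii)$. \qed

\subsection{Proof of Theorem \ref{th:shape} and Theorem \ref{th:neck}}
Assertions $(i)$--$(iii)$ of Theorem \ref{th:shape}, and the smoothness in $(iv)$, are contained in Corollary \ref{cor:basic} and Proposition \ref{prop:compact}$(i)$. Suppose that $d(E)=0$ and let $\lambda_j\to\infty$. By Lemma \ref{lem:comp}, $\lambda_j(E-P)$ subconverges to a weak solution $F\in\sM_{1,N}$, with $h=0$ and $0\in\de F$. By Proposition \ref{prop:entire}$(ii)$, $F=C_{1,N}$. This completes the proof of Theorem \ref{th:shape}.

Let now $E_j$ be as in Theorem \ref{th:neck}. By Proposition \ref{prop:compact}$(iii)$, $V(E_j)$ is bounded away from zero. So $h(E_j)$ is bounded, by \eqref{eq:R}. By Lemma \ref{lem:comp}, $F_j$ subconverges to a weak solution $F\in\sM_{1,N}$, with $h=0$ and $\dist(0,\de F)=1$. The convergence is locally smooth, by Proposition \ref{prop:reg}. If $d(E_j)>0$, we apply Proposition \ref{prop:entire}$(iii)$ to $F$. If $d(E_j)<0$, we apply it to $F^c$, which belongs to $\sM_{N,1}$ after exchanging the variables. \qed

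\subsection{Proof of Theorem \ref{th:cat}}
Let $\cX$ now be the set of functions $\chi=\chi(|x|,|z|)$ on $\R^m\times\R^k$, with values in $[0,1]$, which are nondecreasing in $|x|$ and nonincreasing in $|z|$. Let $\Lambda:=h_B+2$. For $\e\in(0,1)$, $h\in[-\Lambda,\Lambda]$ and $\chi\in\cX$, put
$$
\Psi_\chi:=K_\e*(1-2\chi)+|z|^2-|x|^2,\qquad T(h,\chi):=1_{\{\Psi_\chi<h\}}.
$$
The function $\Psi_\chi$ is strictly increasing in $|z|$ and strictly decreasing in $|x|$. As before, $T$ is continuous with values in $\cX$. Its fixed points are the characteristic functions of sets $E\in\sM_{m,k}$, which satisfy
\begin{equation}\label{eq:Law}
H_\e(E;\cdot)=h+|x|^2-|z|^2\qquad\text{on }\de E.
\end{equation}

We claim that $B_1\subset E$ if $h=\Lambda$. Since $H_\e(E;\cdot)$ is bounded, $B_1((te,0))\subset E$ for large $t$. If the claim fails, then as $t$ decreases to $0$ one of these balls touches $\de E$ from inside. At the contact point, the left hand side of \eqref{eq:Law} is at most $h_B$, while the right hand side is at least $h_B+1$. This proves the claim. In the same way, moving the balls $B_1((0,te))$, we see that $B_1\cap E=\emptyset$ if $h=-\Lambda$.

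Let $r:=\sqrt\e$. On the connected set given by Theorem \ref{th:Browder}, the continuous function $(h,\chi)\mapsto\Psi_\chi(0,re)-h$ is thus negative when $h=\Lambda$, and nonnegative when $h=-\Lambda$. It vanishes at some fixed point $(h_\e,1_{E_\e})$. By strict monotonicity, $\{|z|<r\}\subset E_\e$ and $(0,re)\in\de E_\e$. The sets $F_\e:=E_\e/r\in\sM_{m,k}$ satisfy
$$
H_{\sqrt\e}(F_\e;\cdot)=r^\al\big(h_\e+r^2|x|^2-r^2|z|^2\big)\qquad\text{on }\de F_\e,
$$
and the right hand side tends to $0$ locally uniformly as $\e\to0$. By Lemma \ref{lem:comp}, $F_\e$ subconverges to a weak solution $F\in\sM_{m,k}$, with $h=0$, $\{|z|<1\}\subset F$ and $(0,e)\in\de F$. Proposition \ref{prop:entire}$(iii)$ completes the proof. \qed

\subsection{Proof of Theorem \ref{th:iso}}
Let $E$ be a minimizer. By \cite{CCM}, after a translation, $E$ is unimodal and $H(E;\cdot)=h$ in the viscosity sense, for some $h\in\R$. Given $\xi\in C_c^\infty(\R^n;\R^n)$, consider the flow of the periodic vector field $\sum_{j\in\Z}\xi(\cdot+(2j,0))$. Along this flow, the derivatives at time zero of $\mathcal P$ and of the volume per period are $\cV_0(E;\xi)$ and $\int_E\Div\xi$. By the Lagrange multiplier rule, \eqref{eq:stat} holds with some constant $h'$.

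Take a point of $\de E$ with $0<x<1$ and $z\neq0$. Near this point $E$ is a Lipschitz subgraph. The proof of Lemma \ref{lem:graph} uses only \eqref{eq:stat}, and shows that $\de E$ is smooth there, with $H=h'$. Hence $h'=h$ and $E\in\sD$.

If $V(E)>\overline R^N$, then $E$ is a cylinder by Theorem \ref{th:shape}$(i)$. As $V\to0$, the cylinder has energy $cV^{1-\al/N}$, by scaling. A row of balls with the same volume has energy at most $CV^{1-\al/n}$, which is smaller. So minimizers of small volume are not cylinders, and Proposition \ref{prop:compact}$(iii)$ applies to them. \qed

\end{document}
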